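# Global Solutions of Incompressible Elastodynamics for Anisotropic and Prestretched Materials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider an elastic body of unit density occupying all of $\mathbb R^3$, and let $\eta(t)(X)$ be the position at time $t$ of the particle labelled $X$. If the body is incompressible and stores energy $W(D\eta)$ per unit volume, its motion obeys

$$\det D\eta=1,\qquad \ddot\eta=\operatorname{div}W'(D\eta)-(\nabla p)\circ\eta ,\tag{1}$$

where the pressure $p$ is determined by the constraint. Every homogeneous deformation $\eta=AX$ with $\det A=1$ is a static solution. We ask whether small localized disturbances of it exist for all time.

Ebin [E1] showed that they do for the neo-Hookean energy $W(F)=\frac12|F|^2$ and $A=I$, and he left other materials open. He returned to these in [E2]. The general isotropic case is due to Sideris and Thomases [ST1], [ST2].

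**Theorem 1** ([ST2]). *For an isotropic incompressible material with positive shear modulus, data sufficiently near the undeformed state $A=I$ in a weighted Sobolev norm give a classical solution for all time.*

Lei and F. Wang [LW] later bounded the highest energy uniformly. Lei [Le] and X. Wang [W1] treated two dimensions. For neo-Hookean materials, Zhang and Zhou [ZZ] weakened the smallness condition to the critical space $\dot B^{5/2}_{2,1}\times\dot B^{3/2}_{2,1}$. For compressible materials, Sideris [S] allowed a prestress by pure dilation. In all these works the equilibrium is isotropic, and the shear waves share a single light cone.

This is no longer so if the material is anisotropic, or if a Mooney–Rivlin material is stretched. Two shear waves then travel in each direction, in general at different speeds [CH], [BH]. Under a uniaxial stretch their cones touch along the axis, and the polarizations are discontinuous there.

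We shall prove global existence, decay like $1/t$, and scattering in this situation. Our theorem covers:

- every isotropic material at rest;
- Mooney–Rivlin materials under uniaxial tension or compression of any size;
- a family of unstressed anisotropic materials.

As far as we know, it is the first global result for (1) with two distinct shear speeds.

There are related results for model wave systems. Liess [Li] treated crystal optics with nonlinearities of fourth order, and Anderson [A] treated cubic systems with crossing cones in the plane. Klainerman and X. Wang [KW] treated cubic semilinear systems in space. The closest work is that of X. Wang [W2], who considers two scalar equations with tangent cones and a quadratic semilinear coupling without self-interactions. He also points out that the scaling field and one boost commute with both wave operators. System (1) is quasilinear and nonlocal, contains both self-interactions and cross-interactions, and cannot be diagonalized smoothly.

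Our proof uses the Eulerian variables of [ST2] and three of Klainerman's vector fields [K]. These fields do not give the decay $1/t$ near the axis. They do give the quadratic terms a gain equal to the inverse distance from the axis, and this gain makes no reference to either cone. We convert it into decay by integrating over backward cones, in the manner of John [J]; intersections of forward and backward cones are also studied in [A]. The pairing of sharp decay with slowly growing energies follows [LR].

Triaxial stretches, which produce conical refraction, remain open. We also use many derivatives of the data, so our theorem does not contain the low-regularity result of [ZZ].

## 2. Definitions and Statement of the Theorem

Write $x=(x',x_3)$, $r=|x'|$ and $\xi^\perp=(-\xi_2,\xi_1,0)$. Given positive $c_0,c_1,c_2$, let

$$L(\xi)=(c_0\xi_3^2+c_2|\xi'|^2)I+(c_1-c_2)\,\xi^\perp\otimes\xi^\perp .$$

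This matrix has the eigenvalue $c_0\xi_3^2+c_1|\xi'|^2$ on $\xi^\perp$. On the orthogonal plane, which contains $\xi$, it has the eigenvalue $c_0\xi_3^2+c_2|\xi'|^2$. Hence $L=L(-i\nabla)$ commutes with the projection $\mathbb P$ onto divergence-free fields.

Let $W$ be smooth on $SL_3$ near $A$. Our hypothesis concerns only simple shears.

> **(H)** There are positive $c_0,c_1,c_2$ such that, whenever $a\cdot\xi=0$, the function $f(s)=W((I+s\,a\otimes\xi)A)$ satisfies $f''(0)=a\cdot L(\xi)a$ and $f'''(0)=0$.

The first condition prescribes the linear shear waves. The second is the null condition for them. Here are three examples.

(a) If $W$ is isotropic and $A=I$, then $f$ is an even function of $s|a||\xi|$. So (H) holds, with each $c_j$ equal to the shear modulus, whenever that modulus is positive.

(b) Let $W=\frac12k_1|F|^2+\frac12k_2|F^{-1}|^2$ with $k_1>0$ and $k_2\ge0$, which is the Mooney–Rivlin energy. Let $A=\operatorname{diag}(\theta^{-1/2},\theta^{-1/2},\theta)$ for any $\theta>0$. Then $f$ is quadratic, and $f''=k_1|A\xi|^2|a|^2+k_2|\xi|^2|A^{-1}a|^2$. Since $|\xi|^2a_3^2=|\xi'|^2|a|^2-(a\cdot\xi^\perp)^2$, condition (H) holds with

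$$c_0=k_1\theta^2+k_2\theta,\qquad c_1=k_1\theta^{-1}+k_2\theta,\qquad c_2=k_1\theta^{-1}+k_2\theta^{-2}.$$

The cones are distinct if $k_2>0$ and $\theta\neq1$.

(c) The anisotropic energy $W=\frac12|FB|^2+\frac12|BF^{-1}|^2$, with $B=\operatorname{diag}(b,b,b_3)>0$, is unstressed at $A=I$. The same calculation gives (H) with $c_0=c_2=b^2+b_3^2$ and $c_1=2b^2$.

In each case one may add to $W$ any term that vanishes to fourth order at $A$.

Our unknowns are

$$v=\dot\eta\circ\eta^{-1},\qquad \chi=A\eta^{-1}-\mathrm{id},\qquad g_{kj}=\partial_j\chi_k,\qquad G=I+g,\qquad U=(v,g).$$

Thus $D\eta=G^{-1}A$ at corresponding points. Data are called *admissible* if $\det G=1$, $\operatorname{div}v=0$, and $\chi\to0$ at infinity. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $N=10^5$ and $\delta=10^{-5}$.

**Theorem 2.** *Assume (H). There are $\varepsilon_0,C>0$ with the following property. For admissible data with $\varepsilon=\|\langle x\rangle^2U(0)\|_{H^N}\le\varepsilon_0$, equation (1) has a unique solution with $U\in C([0,\infty);H^N)$ and $\nabla p\in L^2$. It satisfies*

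$$\|U(t)\|_{W^{3,\infty}}\le C\varepsilon(1+t)^{-1},\qquad \|U(t)\|_{H^N}\le C\varepsilon(1+t)^{\delta}.$$

*Moreover, there is a divergence-free solution of $\partial_t^2\chi^++L\chi^+=0$ such that*

$$U(t)-(-\partial_t\chi^+,\nabla\chi^+)(t)\to0\quad\text{in }H^{N/2}\text{ as }t\to\infty .$$

*The constants depend only on upper and lower bounds for the $c_j$ and on bounds for the derivatives of $F\mapsto W(FA)$ near $I$. In particular, they stay uniform as $c_1-c_2\to0$.*

For the proof we rescale time so that $c_0=1$, and we pose the data at $t=1$. We use the vector fields

$$S=t\partial_t+x\cdot\nabla,\qquad \Omega=x_1\partial_2-x_2\partial_1,\qquad K=t\partial_3+x_3\partial_t .$$

Any one of them is written $\Gamma$, and products are written $\Gamma^\alpha$. We also use the following schematic notation, in which finite sums are understood:

- $\partial$ is a first derivative in $t$ or $x$.
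- $m_k$ is a matrix Fourier multiplier whose symbol is smooth for $\xi\ne0$ and homogeneous of degree $k$.
- $q$ is a smooth function of $U$ which is $O(|U|^2)$.

Differentiating symbols gives

$$[\Gamma,m_k]=m_{k-1}\partial,\qquad [\Gamma,\partial]=\partial .\tag{2}$$

The Littlewood–Paley projections are $P_\lambda$, $\lambda\in2^{\mathbb Z}$, and we set

$$\|U\|_*=\sum_\lambda\langle\lambda\rangle^3\|P_\lambda U\|_\infty .$$

Note that $\|m_0U\|_{W^{3,\infty}}\lesssim\|m_0U\|_*\lesssim\|U\|_*$.

## 3. Proof of the Theorem

### The equations

Put $w(G)=W(G^{-1}A)$, extended smoothly to all $G$ near $I$. Up to a multiple of the identity, the Cauchy stress is $-G^Tw'(G)$. Also $\operatorname{div}(G^Tw')=G^T\operatorname{div}w'+\nabla w$. After redefining $p$, equation (1) becomes

$$\partial_t\chi+Gv=0,\qquad \partial_tv+v\cdot\nabla v+G^T\operatorname{div}w'(G)=-\nabla p,\tag{3}$$

with $\operatorname{div}v=0$ and $\det G=1$. We may add to $w$ an affine function, a constant multiple of a $2\times2$ minor of $g$, or a smooth multiple of $\det G-1$. At most the pressure changes.

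**Lemma 3.** *If a homogeneous polynomial $f(g)$ of degree $d\ge2$ vanishes at every $a\otimes\xi$ with $a\cdot\xi=0$, then it lies in the ideal generated by $\operatorname{tr}g$ and the $2\times2$ minors.*

*Proof.* The polynomial $f(a\otimes\xi)$ is divisible by $a\cdot\xi$. The quotient has degree $d-1$ in each of $a$ and $\xi$, so it has the form $f_1(a\otimes\xi)$. Then $f-f_1\operatorname{tr}g$ vanishes at every $a\otimes\xi$. Two monomials in $g$ which agree at every $a\otimes\xi$ differ by exchanges of column indices, so they are equal modulo the minors. ∎

Define a positive definite quadratic form $e$ by

$$\begin{aligned}2e(g)={}&\sum_kg_{k3}^2+c_2(g_{31}^2+g_{32}^2)+\min(c_1,c_2)\sum_{k,j\le2}g_{kj}^2\\&+(c_1-c_2)_+(g_{21}-g_{12})^2+(c_2-c_1)_+(g_{11}+g_{22})^2 .\end{aligned}$$

Then $2e(a\otimes\xi)=a\cdot L(\xi)a$ and $\operatorname{div}e'(\nabla\chi)=-L\chi$.

By (H) and Lemma 3, the quadratic part of $w$ differs from $e$ by minors and a term $l(g)\operatorname{tr}g$ with $l$ linear. We subtract from $w$ its affine part, these minors, and $l(g)(\det G-1)$. Along simple shears this changes $w$ only by an affine function. We may therefore assume that

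$$w(I+g)=e(g)+w_3(g)+O(|g|^4),\tag{4}$$

where the cubic $w_3$ lies in the ideal of Lemma 3.

The constraint $\det G=1$ says that $\operatorname{div}\chi$ equals a sum of $2\times2$ minors of $g$ minus $\det g$. In particular, $\operatorname{div}\chi=q$. By (3), $\partial_tv+\nabla p=L\chi+\operatorname{div}q$. Applying $I-\mathbb P$, which commutes with $L$, we get

$$p=m_0q .\tag{5}$$

Set $\mathcal TU=(\partial_tv+\operatorname{div}e'(g),\ \partial_tg+\nabla v)$. Taking the gradient of the first equation in (3), we obtain

$$\mathcal TU+B_j(U)\partial_jU=-(\nabla p,0),\qquad B_j(0)=0 .\tag{6}$$

We also have $\mathcal TU=m_1q$, and hence $\partial_tU=m_1(U+q)$.

The equation for $g$ reads $\partial_tg_{kj}+v\cdot\nabla g_{kj}+G_{ki}\partial_jv_i=0$. Comparing it with (3) shows that (6) is symmetrized by $H=\operatorname{diag}(I,w''(G))$, which is positive for small $g$. Consequently, if $\phi=(\phi_v,\phi_g)$ solves

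$$\mathcal T\phi+B_j(U)\partial_j\phi=F-(\nabla\pi,0),\tag{7}$$

then

$$\frac d{dt}\int H\phi\cdot\phi\lesssim\|\partial U\|_\infty\|\phi\|_2^2+\|\phi\|_2\|F\|_2+\|\operatorname{div}\phi_v\|_2\|\pi\|_2 .\tag{8}$$

**Theorem 4** (short time existence). *For admissible data with $\varepsilon$ small, (6) has a unique solution $U\in C([1,T);H^N)$ with $T>2$. It can be continued as long as $\|U\|_{H^N}$ is bounded and $\|U\|_\infty$ is small. Furthermore, $\langle x\rangle^2U\in C([1,T);H^{N-1})$, and $\|\langle x\rangle^2U\|_{H^N}\lesssim\varepsilon$ on $[1,2]$.*

The unweighted statement is the standard local theory; see [ES], and [M] for the energy method, which applies to (6) through (8).

For the weights, repeat the $H^N$ estimate with the weight $\min(\langle x\rangle,n)^j$, first for $j=1$ and then for $j=2$, and let $n\to\infty$. The pressure enters only through $\|\langle x\rangle^{j-1}p\|_{H^N}$. This is bounded by $C\|\langle x\rangle^{j-1}q\|_{H^N}$, because $\langle x\rangle^2$ is an $A_2$ weight on $\mathbb R^3$.

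Since $m_1$ maps $\langle x\rangle^{-2}H^{k+1}$ into $\langle x\rangle^{-2}H^k$, time derivatives of $U$ carry the same weight. All norms used below are therefore finite and continuous in $t$, and they are $O(\varepsilon)$ on $[1,2]$.

### The null structure

Let $\Lambda=L^{1/2}$ and $V=v+i\Lambda\chi$. Then $V=m_0U$ and $U=m_0V+m_0\bar V$. By (3),

$$(\partial_t+i\Lambda)V=\mathcal N,\tag{9}$$

where

$$\mathcal N=-\mathbb P\big(v\cdot\nabla v+G^T\operatorname{div}w'+L\chi\big)-L(I-\mathbb P)\chi-i\Lambda(v\cdot\nabla\chi)=m_1q .$$

Write $Q(f,h)$ for any of the forms $\partial_if\,\partial_jh-\partial_jf\,\partial_ih$, $1\le i,j\le3$.

**Proposition 5.** *$\mathcal N$ is a finite sum of terms $m_0\mathcal R$, where each $\mathcal R$ has the form $Q(m_{-1}U,m_0U)$ or $q\nabla U$.*

*Proof.* We have $\chi=m_{-1}U$ and $v=\operatorname{curl}\psi$ with $\psi=m_{-1}U$. Hence $v\cdot\nabla h$ is a sum of forms $Q(\psi,h)$. This handles $v\cdot\nabla v$ and $\Lambda(v\cdot\nabla\chi)=m_0\nabla Q(\psi,\chi)$.

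A minor of $g$ is a form $Q(\chi,\chi)$. This handles $L(I-\mathbb P)\chi=m_0\nabla\operatorname{div}\chi$.

By (4), what remains is

$$G^T\operatorname{div}w'+L\chi=-g^TL\chi+\operatorname{div}w_3'(g)+q\nabla U .$$

Write $(L\chi)_k=-C^{ij}_{kl}\partial_i\partial_j\chi_l$ with $C^{ij}_{kl}=C^{ji}_{lk}$. Up to sign, the components of $\operatorname{curl}(g^TL\chi)$ are

$$C^{ij}_{kl}Q(\partial_i\partial_j\chi_l,\chi_k)=C^{ij}_{kl}\,\partial_iQ(\partial_j\chi_l,\chi_k)-C^{ij}_{kl}Q(\partial_j\chi_l,\partial_i\chi_k).$$

The last sum vanishes by antisymmetry. Since $\mathbb P=m_{-1}\operatorname{curl}$, the term $\mathbb P(g^TL\chi)$ has the required form.

Finally, $w_3$ is a sum of terms $f_1(g)\operatorname{tr}g$ and $l(g)d(g)$, with $f_1$ quadratic, $l$ linear and $d$ a minor. The first kind contributes $\nabla f_1+\operatorname{div}(f_1'\operatorname{tr}g)$. Here $\mathbb P$ kills the gradient, and the other term is $q\nabla U$ because $\operatorname{tr}g=q$. The second kind contributes $l'\nabla d+\operatorname{div}(l\,d')$, which consists of terms $\nabla Q(\chi,\chi)$ and $Q(l(g),\chi)$. ∎

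### The bootstrap

Fix a large constant $R$, and put

$$\varphi=(|x|-Rt)_+,\qquad \mathcal I=\{|x|\le2Rt\}.$$

Outside $\mathcal I$ we have $t+|x|\lesssim\varphi$. Define

$$\begin{aligned}E(t)={}&\|U\|_{H^N}+\sum_{|\alpha|\le2}\|\Gamma^\alpha U\|_2+\sum_{|\alpha|\le1}\big(\|\nabla\Gamma^\alpha U\|_2+\|\Gamma^\alpha U\|_{\dot H^{-1}}\big)\\&+\|\varphi U\|_2+\|\varphi^2\nabla U\|_2+\|\varphi^2\nabla^2U\|_2 .\end{aligned}$$

Suppose that on $[1,T^*]$, where $T^*\ge2$,

$$t\|U(t)\|_*\le\varepsilon_1,\qquad E(t)\le\varepsilon_1t^\delta ,\tag{10}$$

with $\varepsilon_1$ small. We shall prove the same bounds with $C(\varepsilon+\varepsilon_1^{3/2})$ in place of $\varepsilon_1$.

From (2), (10) and $\partial_tU=m_1(U+q)$ we get

$$\begin{gathered}\|\partial U\|_{W^{1,\infty}}\lesssim\varepsilon_1t^{-1},\qquad \|\partial_tU\|_{H^2}+\|\partial_t^2U\|_2+\|\partial\Gamma U\|_2\lesssim\varepsilon_1t^\delta,\\ \|m_{-1}q\|_2+\|m_{-1}\partial_tq\|_2\lesssim\varepsilon_1^2 .\end{gathered}\tag{11}$$

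The last bound uses $L^{6/5}\subset\dot H^{-1}$ and $\|U\|_3\lesssim\varepsilon_1t^{-1/3+\delta}$.

Calderón's theorem [C] states that $[\varphi,m_1]$ is bounded on $L^2$, with norm at most $C\|\nabla\varphi\|_\infty$. Since $[\varphi,m_0]\partial_jh=[\varphi,m_0\partial_j]h+m_0(h\,\partial_j\varphi)$, it follows that

$$\|\varphi\,m_0f\|_2\lesssim\|\varphi f\|_2+\|f\|_{\dot H^{-1}} .\tag{12}$$

By a *slab* we mean a set $\Sigma=[T/2,T]\times\mathbb R^3$ with $2\le T\le T^*$. Any interval $[1,t]$ consists of the time intervals of slabs with $T=t,t/2,\dots$, together with an initial interval $[1,t_0]$, $t_0<2$.

### Energy estimates

**Lemma 6.** *On each slab,*

$$\|\Gamma U\|_{L^4(\Sigma)}+\|\nabla\Gamma U\|_{L^4(\Sigma)}\lesssim\varepsilon_1T^{-1/4+\delta/2}.$$

*Proof.* The inequality $\|f\|_4^2\le\|f\|_\infty\|f\|_2$ gives this bound for $U$ and $\partial U$. So it suffices to treat $\Gamma\nabla^jU$ for $j=0,1$.

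In the coordinates $\log t$ and $z=x/t$, the field $S$ is differentiation in $\log t$. Moreover $K=z_3S+Y$, where $Y=\partial_{z_3}-z_3\,z\cdot\partial_z$ is purely spatial. We claim that

$$\|\Gamma h\|^2_{L^4(\Sigma\cap\mathcal I)}\lesssim\|h\|_{L^\infty(\Sigma)}\sum_{|\alpha|\le2}\|\Gamma^\alpha h\|_{L^2(\Sigma)} .\tag{13}$$

For $S$ this is the Gagliardo–Nirenberg inequality on an interval of length $\log2$, integrated in $z$. For $X=\Omega$ or $Y$, take a cutoff $\zeta(z)$ equal to one on $\mathcal I$, and integrate by parts in $\int\zeta^4(Xh)^4\,dz$. This gives

$$\|\zeta Xh\|_4^2\lesssim\|h\|_\infty\big\||X^2h|+|Xh|\big\|_{L^2(\operatorname{supp}\zeta)} .$$

For bounded $z$, both $Xh$ and $X^2h$ are bounded by $C\sum_{|\alpha|\le2}|\Gamma^\alpha h|$. This proves (13).

Apply (13) to $h=P_\lambda\nabla^jU$ for $\lambda>1$, and to $h=P_{\le1}\nabla^jU$, counted as $\lambda=1$. By (10), $\|h\|_\infty\lesssim\lambda^{j-3}\varepsilon_1/T$. The commutators of $\Gamma^\alpha$ with $P_\lambda\nabla^j$ are multipliers of size $\lambda^j$ acting on quantities bounded in (10) and (11). So $\|\Gamma^\alpha h\|_2\lesssim\lambda^j\varepsilon_1T^\delta$ at each time. The sum over $\lambda$ converges, which proves the lemma in $\mathcal I$.

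Outside $\mathcal I$, equation (6) gives

$$|\Gamma\nabla^jU|\lesssim\sum_{k=1,2}\big(\varphi|\nabla^kU|+|x||\nabla^kp|\big).$$

For $k=1,2$ we have $\|\varphi\nabla^kU\|_4^2\le\|\nabla^kU\|_\infty\|\varphi^2\nabla^kU\|_2\lesssim\varepsilon_1^2t^{\delta-1}$. By (5),

$$x\nabla^kp=m_0(x\nabla^kq)+m_0\nabla^{k-1}q .$$

Since $|x|\le Rt+\varphi$ and $|U|+|\nabla U|\lesssim\varepsilon_1/t$, this obeys the same $L^4$ bound. ∎

**Proposition 7.** *On $[1,T^*]$ we have $E(t)\lesssim(\varepsilon+\varepsilon_1^{3/2})t^\delta$.*

*Proof.* We treat the parts of $E$ in turn.

*The $H^N$ norm.* Take $\phi=\nabla^kU$ in (8). Then $\operatorname{div}\phi_v=0$, and the Moser inequalities give $\|F\|_2\lesssim\varepsilon_1^2t^{\delta-1}$. Integration in time gives the bound.

*The exterior norms.* Repeat the proof of (8) for $\phi=\nabla^kU$ with the weight $\varphi^{2j}$, where $(j,k)=(1,0),(2,1),(2,2)$. If $R$ is large, the terms in which the hyperbolic operator differentiates $\varphi$ have a nonpositive sum. The pressure contributes at most $C\|\varphi^j\nabla^kU\|_2\|\varphi^{j-1}\nabla^kp\|_2$. By (5) and (12),

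$$\|\varphi^{j-1}\nabla^kp\|_2\lesssim\varepsilon_1^2t^{\delta-1}.$$

For $k=0$ we have $F=0$, and otherwise $|F|\lesssim|\nabla U|(|\nabla U|+|\nabla^2U|)$. So each weighted energy has derivative at most $C\varepsilon_1^3t^{2\delta-1}$.

*Commuting the vector fields.* Let $\mathcal L=\partial_t^2+L$. Then $[\mathcal L,K]=0$ and $[\mathcal L,S]=2\mathcal L$. Also $\mathcal L$ commutes with $h\mapsto\Omega h-e_3\times h$. Let $\hat\Gamma^\alpha$ denote $\Gamma^\alpha$ with $\Omega$ modified in this way. There are constant matrices $b_{\alpha\beta}$ such that

$$(-\partial_t,\nabla)\hat\Gamma^\alpha=\tilde\Gamma^\alpha(-\partial_t,\nabla),\qquad \tilde\Gamma^\alpha=\Gamma^\alpha+\sum_{|\beta|<|\alpha|}b_{\alpha\beta}\Gamma^\beta .$$

Put $U^\alpha=\tilde\Gamma^\alpha U$. By induction on $|\alpha|$, it suffices to estimate $U^\alpha$ in place of $\Gamma^\alpha U$.

For any field $h$ we have $\mathcal T(-\partial_th,\nabla h)=(-\mathcal Lh,0)$. Moreover,

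$$(-\partial_t\chi,\nabla\chi)=U+(q,0),\qquad \mathcal L\chi=m_1q+\partial_tq .$$

Taking $h=\hat\Gamma^\alpha\chi$ and using (2), we find for $|\alpha|\le2$ that

$$\mathcal TU^\alpha=\Gamma^\alpha\mathcal TU+\sum_{|\beta|<|\alpha|}m_0\partial\Gamma^\beta q .\tag{14}$$

By (2) and (5),

$$\Gamma^\alpha\nabla p=\nabla m_0\Gamma^\alpha q+\sum_{|\beta|<|\alpha|}m_0\partial\Gamma^\beta q+m_{-1}\partial_t^2q ,\tag{15}$$

where the last term occurs only if $|\alpha|=2$.

*The $\dot H^{-1}$ norms.* For $|\alpha|\le1$, equation (14) and $\mathcal TU=m_1q$ give

$$\mathcal TU^\alpha=m_1\Gamma^\alpha q+m_1q+m_0\partial_tq .$$

Adding a suitable $m_0q$ to $U^\alpha$ removes the last term, at the cost of another $m_1q$. The correction is $O(\varepsilon_1^2)$ in $\dot H^{-1}$ by (11). The remaining source is $O(\varepsilon_1^2t^{\delta-1})$ in $\dot H^{-1}$. The bound follows because $\mathcal T$ is symmetrizable and has constant coefficients.

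*One vector field.* For $|\alpha|=1$, let $\phi=\nabla^kU^\alpha$ with $k\le1$. By (6), (14) and (15), it solves (7) with $\pi=m_0\nabla^k\Gamma q$. Each product in $F$ or $\pi$ has one factor bounded in $L^\infty$ by $C\varepsilon_1/t$ and another bounded in $L^2$ by $C\varepsilon_1t^\delta$. Also $\operatorname{div}\phi_v=\nabla^k\partial U$, since $\operatorname{div}v=0$. So (8) gives the bound.

*Two vector fields.* For $|\alpha|=2$, let $\phi=U^\alpha+m_{-1}\partial_tq$, with the multiplier chosen to cancel the last term of (15). This produces only new terms $m_0\partial_tq$ and $B_j(U)m_0\partial_tq$. The correction is $O(\varepsilon_1^2)$ in $L^2$ by (11).

Thus $\phi$ solves (7) with $\pi=m_0\Gamma^\alpha q$. The only products not of the kind just described are bounded by $C|\Gamma U|(|\Gamma U|+|\nabla\Gamma U|)$. Hence

$$\|F\|_2+\|\pi\|_2\lesssim\varepsilon_1^2t^{\delta-1}+\|\Gamma U\|_4\big(\|\Gamma U\|_4+\|\nabla\Gamma U\|_4\big).$$

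By Lemma 6, the integral of this over $[T/2,T]$ is $O(\varepsilon_1^2T^\delta)$. Furthermore,

$$\operatorname{div}\phi_v=\sum_{|\beta|\le1}\partial\Gamma^\beta U+m_0\partial_tq ,$$

which is $O(\varepsilon_1t^\delta)$ in $L^2$. By (8), the energy of $\phi$ increases by at most $C\varepsilon_1^3T^{2\delta}$ on each slab. Summing over slabs finishes the proof. ∎

### The fundamental solution

Let

$$\rho_c(x)=(x_3^2+r^2/c)^{1/2},\qquad M_c(\tau,x)=\langle\tau\rangle^{-1}\langle\tau-\rho_c(x)\rangle^{-3/2}.$$

Let $\nu$ be the sum of the point masses at $c_1$ and $c_2$ and Lebesgue measure on the interval between them.

**Lemma 8.** *For $\tau\ge0$, the kernel of $P_\lambda m_0e^{-i\tau\Lambda}m_0$ is bounded by*

$$C\max(\lambda^{1/2},\lambda^3)\int M_c(\tau,x)\,d\nu(c).$$

*Proof.* Let $f(\sigma)=e^{-i\tau\sigma}\zeta(\sigma/\lambda)$, where $\zeta\in C_c^\infty(0,\infty)$ is chosen so that $P_\lambda\zeta(\Lambda/\lambda)=P_\lambda$. With $\omega_c=(\xi_3^2+c|\xi'|^2)^{1/2}$, we have

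$$f(\Lambda(\xi))=f(\omega_{c_2})I+\big(f(\omega_{c_1})-f(\omega_{c_2})\big)\frac{\xi^\perp\otimes\xi^\perp}{|\xi'|^2}.$$

The kernel of $f(\omega_c)$ is $k_c(r,x_3)=c^{-1}k_1(r/\sqrt c,x_3)$. The radial inversion formula

$$k_1=\frac1{2\pi^2|x|}\int f(\sigma)\,\sigma\sin(\sigma|x|)\,d\sigma$$

and integration by parts give, for every $n$,

$$|k_c|\lesssim_n\lambda^3\langle\lambda\tau\rangle^{-1}\langle\lambda(\tau-\rho_c)\rangle^{-n}.\tag{16}$$

Put $h=k_{c_1}-k_{c_2}$, which is radial in $x'$. Let $\Delta'=\partial_1^2+\partial_2^2$. For $i,j\le2$,

$$\partial_i\partial_j\Delta'^{-1}h=\frac{x_ix_j}{r^2}h+\Big(\delta_{ij}-\frac{2x_ix_j}{r^2}\Big)\frac1{r^2}\int_0^rh(r_1,x_3)\,r_1\,dr_1 .$$

By scaling, $\partial_c\int_0^rk_c\,r_1\,dr_1=-r^2k_c/(2c)$. Therefore

$$\frac1{r^2}\int_0^rh\,r_1\,dr_1=-\int_{c_2}^{c_1}k_c\,\frac{dc}{2c}.$$

So the kernel of $f(\Lambda)$ is bounded by $C\int|k_c|\,d\nu$.

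The remaining frequency-localized multipliers are convolutions with Schwartz functions at scale $1/\lambda$, and these preserve the bound (16). Taking $n=3/2$ gives the lemma. ∎

### Pointwise decay

We first bound the terms $\mathcal R$ of Proposition 5. Let $\Psi$ be a finite sum of terms $|m_0U|$ and $|m_1U|$, including $|U|$, $|\nabla U|$ and the gradients of the arguments of $Q$. By (10) and (12),

$$|\mathcal R|\lesssim\Psi^2,\qquad \|\Psi\|_\infty\lesssim\varepsilon_1t^{-1},\qquad \|\Psi\|_2+\|\varphi\Psi\|_2\lesssim\varepsilon_1t^\delta .\tag{17}$$

The spatial fields $\Omega$ and

$$Y=K-\frac{x_3}tS=\frac{t^2-x_3^2}t\,\partial_3-\frac{x_3r}t\,\partial_r$$

are orthogonal. In $\mathcal I$ both have length $\gtrsim r$, as one sees by considering $|x_3|\ge t/2$ and $|x_3|\le t/2$ separately. Complete their directions to an orthonormal frame. In this frame, each product in $\nabla f\times\nabla h$ contains a derivative along $\Omega$ or $Y$. Thus in $\mathcal I$,

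$$|Q(f,h)|\lesssim r^{-1}\big(|\Gamma f||\nabla h|+|\nabla f||\Gamma h|\big).$$

Let $\Theta=(\Gamma U,U,q)$. By (2), $\Gamma m_kU=m_k\Theta$. For the cubic terms we use $|U|\lesssim t^{-1}\lesssim\langle r\rangle^{-1}$. Altogether,

$$|\mathcal R|\lesssim\langle r\rangle^{-1}\Phi\Psi\quad\text{in }\mathcal I,\qquad \Phi=|m_{-1}\Theta|+|m_0\Theta|+\Psi ,\tag{18}$$

and $\|\Phi\|_2\lesssim\varepsilon_1t^\delta$.

Use (18) on $\mathcal I\cap\{r\ge t^{1/4}\}$. Use (17) on the rest of $\mathcal I$, which has volume $O(t^{3/2})$, and also outside $\mathcal I$. This gives

$$\|\mathcal N(t)\|_2\lesssim\varepsilon_1^2t^{-5/4+\delta}\le\varepsilon_1^2t^{-6/5}.\tag{19}$$

Now fix $t\in[2,T^*]$, a point $x$, and $c\in\operatorname{supp}\nu$. Fix also a slab $\Sigma$ with $T=t$ or $T\le t/2$. Points of $\Sigma$ are written $(s,y)$, and

$$r=|y'|,\qquad \tau=t-s,\qquad \varpi=\langle\tau-\rho_c(x-y)\rangle^{-3/2},\qquad M=\langle\tau\rangle^{-1}\varpi .$$

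The next lemma says that the solution cannot concentrate on the backward cone from $(t,x)$.

**Lemma 9.** $\|\varpi\Psi\|_{L^2(\Sigma\cap\mathcal I)}\lesssim\varepsilon_1T^{0.49}$.

*Proof.* We may assume that $T$ is large. Let $s_1=T^{1/10}$, and let $f$ be $U(s_1)$ restricted to $|y|\le2Rs_1$. Then $\|f\|_1\lesssim\varepsilon_1s_1^{3/2+\delta}$. By (9), (19) and the bound on $\varphi U$,

$$\|V(s)-e^{-i(s-s_1)\Lambda}m_0f\|_2\lesssim\varepsilon_1s_1^{-1/5}.$$

It suffices to estimate $\varpi\,m_jV$ for $j=0,1$.

Frequencies above $T^{1/100}$ are negligible by the $H^N$ bound. At lower frequencies, the error just displayed contributes at most $C\varepsilon_1T^{1/2+1/100-1/50}$, which is acceptable. By Lemma 8 and Minkowski's inequality, the free wave contributes at most

$$CT^{4/100}\|f\|_1\sup_{c',\,|y_0|\le2Rs_1}\|\varpi\,M_{c'}(s-s_1,y-y_0)\|_{L^2(\Sigma\cap\mathcal I)} .\tag{20}$$

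Translate so that $y_0=0$, and integrate in $s$ first. The square of the last norm is then at most

$$CT^{-2}\int_{|y|\lesssim T}\langle t-s_1-h(y)\rangle^{-3}dy,\qquad h(y)=\rho_c(x-y)+\rho_{c'}(y).$$

Both summands of $h$ are convex. On the set $|y_1|\le|y_2|$, $|y|\lesssim T$, we have $\partial_1^2\rho_{c'}\gtrsim1/T$. Hence, on each segment of this set parallel to the $y_1$ axis, $h$ lies in a given unit interval only on a set of length $O(T^{1/2})$. The set $|y_2|\le|y_1|$ is symmetric.

The integral is therefore $O(T^{5/2})$, and the norm in (20) is $O(T^{1/4})$. So (20) is $O(\varepsilon_1T^{0.44+\delta})$. ∎

**Proposition 10.** *For each $\mathcal R$,*

$$\iint_\Sigma M|\mathcal R|\,dy\,ds\lesssim\varepsilon_1^2\,t^{-1}T^{-1/4000}.$$

*Proof.* Put $\kappa=1/250$, $\ell=T^{1-\kappa}$ and $\mu=T^{-\kappa/6}$. Let $\Sigma_1$ be the part of $\Sigma\cap\mathcal I$ where $r\le\ell$ or $\tau\le\ell$, and let $\Sigma_2$ be the rest of $\Sigma\cap\mathcal I$. We note that

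$$\int_{T/2}^T\langle\tau\rangle^{-1}ds\lesssim t^{-1}T\log 2T .\tag{21}$$

*(i) Outside $\mathcal I$.* By (17), the $L^1$ norm of $\mathcal R(s)$ there is $O(\varepsilon_1^2T^{2\delta-2})$. By (21), the contribution is $O(\varepsilon_1^2t^{-1}T^{-1/2})$.

*(ii) The set $\Sigma_2$.* Here $M\lesssim t^{-1}T^\kappa\varpi$ and $r^{-1}\le T^{\kappa-1}$. By (18), the Cauchy–Schwarz inequality and Lemma 9, the contribution is at most

$$C\varepsilon_1^2t^{-1}T^{2\kappa-1}\,T^{1/2+\delta}\,T^{0.49}=C\varepsilon_1^2t^{-1}T^{\delta-0.002}.$$

On $\Sigma_1$ we use (18) and $\Psi\lesssim\varepsilon_1/T$. We split $\Phi\le\Phi_1+|h|$, where $h=P_{\le\mu}m_{-1}\Theta$ and $\Phi_1$ collects the other terms. By Lemma 6, (10) and (11),

$$\|\Phi_1\|_{L^4(\Sigma)}\lesssim\varepsilon_1\mu^{-1}T^{-1/4+\delta},\qquad \|h(s)\|_2\lesssim\varepsilon_1T^\delta .$$

*(iii) The term $\Phi_1$.* We claim that

$$\iint_{\Sigma_1}(M/r)^{4/3}\lesssim(T/t)^{4/3}\ell^{1/3}.\tag{22}$$

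Suppose first that $T\le t/2$. Then $r\le\ell$ throughout $\Sigma_1$, and $\int M^{4/3}ds\lesssim t^{-4/3}$. The integral of $r^{-4/3}$ over $\{r\le\ell,\ |y|\lesssim T\}$ is $O(T\ell^{2/3})$. This gives (22).

Suppose next that $T=t$. Then $\int M^{4/3}ds\lesssim\langle x-y\rangle^{-4/3}$. After integration in $y_3$, the part $r\le\ell$ is bounded by

$$C\int_{|y'|\le\ell}|x'-y'|^{-1/3}|y'|^{-4/3}dy'\lesssim\ell^{1/3}.$$

For the part $r>\ell$, $\tau\le\ell$, we use $\int_{|y|\lesssim T}\varpi^{4/3}dy\lesssim\langle\tau\rangle^2+T$. This part is bounded by

$$C\ell^{-4/3}\int_0^\ell\langle\tau\rangle^{-4/3}(\langle\tau\rangle^2+T)\,d\tau\lesssim\ell^{1/3},$$

because $T\le\ell^{5/3}$. This proves (22).

By Hölder's inequality, $\Phi_1$ therefore contributes at most

$$C\varepsilon_1^2\,T^{-1}\mu^{-1}T^{-1/4+\delta}\,(T/t)\,\ell^{1/4}=C\varepsilon_1^2t^{-1}T^{\delta-\kappa/12}.$$

*(iv) The term $h$.* Since $h$ has frequencies $\lesssim\mu$,

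$$|h(y)|^2\lesssim\int\mu^3\langle\mu(y-z)\rangle^{-4}|h(z)|^2dz .$$

At a fixed time, the integral of $\varpi$ over any ball of radius $1/\mu$ is $O(\mu^{-2})$. Hence

$$\int\varpi|h|^2dy\lesssim\mu\|h\|_2^2 .$$

Divide the slab into pieces on which $\langle\tau\rangle\sim J$, with $J$ dyadic, and let $J_*=\min(J,T)$. Such a piece has duration $O(J_*)$. On it,

$$\int\varpi\,ds\lesssim\langle(x_3-y_3)/J\rangle^{-3/2}.$$

The part of the piece in $\mathcal I$ therefore satisfies $\iint\varpi\langle r\rangle^{-2}\lesssim J_*\log2T$. By the Cauchy–Schwarz inequality, the piece contributes at most

$$C\varepsilon_1^2\,T^{\delta-1}\mu^{1/2}\,(J_*/J)\,(\log2T)^{1/2}.$$

There are $O(\log2T)$ pieces, and on each of them $J_*/J\lesssim T/t$. The total is $O(\varepsilon_1^2t^{-1}T^{\delta-\kappa/12}\log^22T)$.

Since $\kappa/12-\delta>1/4000$, all four contributions are acceptable. ∎

We can now finish the proof of Theorem 2. By (9),

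$$V(t)=e^{-i(t-t_0)\Lambda}V(t_0)+\sum_T\int_{T/2}^Te^{-i(t-s)\Lambda}\mathcal N(s)\,ds .$$

By Lemma 8, the first term has $\|\cdot\|_*$ norm at most $Ct^{-1}\|U(t_0)\|_{W^{7,1}}\lesssim\varepsilon/t$.

Let $\sigma=1/28000$, and consider one slab. By Lemma 8 and Propositions 5 and 10, the frequencies $\lambda\le T^\sigma$ contribute at most

$$CT^{6\sigma}\,\varepsilon_1^2t^{-1}T^{-7\sigma}.$$

For $\lambda>T^\sigma$ we use $\mathcal N=m_1q$ and the Moser inequality $\|q\|_{W^{N,1}}\lesssim\|U\|_{H^N}^2$. By Lemma 8 and (21), these frequencies contribute at most

$$C\varepsilon_1^2\,T^{2\delta-\sigma(N-7)}\,t^{-1}T\log2T\lesssim\varepsilon_1^2t^{-1}T^{-1}.$$

Summing over the slabs, we obtain

$$t\|U(t)\|_*\lesssim\varepsilon+\varepsilon_1^2 .$$

Together with Proposition 7, this improves (10) if we take $\varepsilon_1=C_0\varepsilon$, with $C_0$ large and then $\varepsilon_0$ small. By continuity and Theorem 4, the solution is global and (10) holds for all $t$. The motion $\eta$ is recovered as the flow of $v$. No estimate involved division by $c_1-c_2$, so the constants have the stated dependence.

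For scattering, interpolate between (19) and $\|\mathcal N\|_{H^{N-1}}\lesssim\varepsilon^2t^{\delta-1}$. This shows that $\|\mathcal N\|_{H^{N/2}}$ is integrable in time. Hence $e^{it\Lambda}V(t)$ converges in $H^{N/2}$ to a limit $V^+$. Because $(I-\mathbb P)V=m_0q\to0$, this limit is divergence-free. The required free wave is $\chi^+=\Lambda^{-1}\operatorname{Im}(e^{-it\Lambda}V^+)$. ∎
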